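\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{notation}[theorem]{Notation}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Hodd}{\mathcal{H}^{\mathrm{odd}}(2g-2)}
\newcommand{\NUE}{\Theta_{\mathrm{NUE}}}
\newcommand{\f}{\mathbf{f}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\df}{def}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\dist}{dist}

\title[Non-uniquely ergodic directions in odd minimal strata]{Hausdorff dimension of non-uniquely ergodic directions in odd minimal strata}
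\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let $g\ge3$. We prove that every surface in $\Hodd$ which has a dense $\GL_2^+(\R)$-orbit and satisfies a weak, explicit Diophantine condition has a set of non-uniquely ergodic directions of Hausdorff dimension $1/2$. The condition fails only on a set of transverse Hausdorff dimension zero. It holds for algebraic periods outside the quadratic case, and it cannot be dropped.
\end{abstract}
\maketitle

\section{Introduction}
A \textit{translation surface} $X=(X,\omega)$ consists of a closed Riemann surface and a holomorphic $1$-form that does not vanish identically. The forms of genus $g$ with a single zero make up the stratum $\mathcal H(2g-2)$, on which $\GL_2^+(\R)$ acts. For $g\ge3$ we study its non-hyperelliptic component of odd spin parity, $\Hodd$; see \cite{KZ}.

The real and imaginary parts of $\omega$ span a plane $P(X)\subset H^1(X;\R)$, which is constant along orbits. Fix an integral basis of cohomology. It gives a distance on the Grassmannian of planes, and it gives each algebraic plane $Q$ a height $\hgt(Q)$, the absolute Weil height of its Pl\"ucker vector.

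\begin{definition}\label{def:dio}
A plane is \emph{quadratic} if it is defined over $\Q$ or over a real quadratic field. The surface $X$ is \emph{Diophantine} if there are $c>0$ and $\kappa\ge1$ such that
\[
\dist(P(X),Q)\ge c\exp\bigl(-(\log\hgt(Q))^{\kappa}\bigr)\qquad\text{for every quadratic plane }Q.
\]
\end{definition}

This does not depend on the basis. Torus covers and the eigenforms of genus two have quadratic planes.

Let $\NUE(X)$ be the set of directions in which the straight-line flow is not uniquely ergodic. A minimal straight-line flow has at most $g$ ergodic probability measures \cite{Ka}. Let $\Theta_g(X)\subset\NUE(X)$ be the set of minimal directions that attain this bound. Our main result is the following.

\begin{theorem}\label{thm:main}
Let $g\ge3$, and let $X\in\Hodd$ be Diophantine with a dense $\GL_2^+(\R)$-orbit. Then
\[
\dim_H\NUE(X)=\dim_H\Theta_g(X)=\frac12 .
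\]
\end{theorem}

\begin{corollary}\label{cor:main}
There is a finite union $Z$ of proper affine invariant submanifolds of $\Hodd$ with the following properties.
\begin{enumerate}
\item The area-one surfaces outside $Z$ with $\dim_H\NUE\ne1/2$ form a set of Hausdorff dimension at most $3$, the dimension of a single $\SL_2(\R)$-orbit.
\item If $X\notin Z$ has algebraic periods and $P(X)$ is not quadratic, then $\dim_H\NUE(X)=1/2$.
\end{enumerate}
\end{corollary}

Explicit examples in every genus appear in Section~\ref{sec:initial}. Some arithmetic hypothesis is necessary.

\begin{proposition}\label{prop:residual}
For a residual set of $X\in\Hodd$, the orbit of $X$ is dense and $\dim_H\NUE(X)=0$.
\end{proposition}

We do not decide whether the dimension is always $0$ or $1/2$ on the exceptional set, and we do not treat the other components.

The lower bound comes from a tree of splittings of $X$ into a cylinder and $g-1$ slit tori. A splitting has a child when all its tori have short vectors at the same point of a horocycle orbit. Proposition~\ref{prop:sync} produces such points with polynomial bounds, by an elementary argument. The area exchanged along a branch must be summable, so the vectors must become shorter as the tree grows. We show that they can be shortened unless two neighbouring splittings are both almost parabolic, with several siblings of the same kind. In that case $P(X)$ is close to a quadratic plane. We then keep branching by Dehn twists, which preserve the exchanged area and push the surface away from that plane. The Diophantine condition bounds the length of this stage.

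\subsection{History}
Kerckhoff, Masur and Smillie \cite{KMS} proved that $\NUE(X)$ has measure zero, and Masur \cite{Ma} proved that $\dim_H\NUE(X)\le1/2$. By Masur and Smillie \cite{MS}, the dimension is almost everywhere equal to a positive constant on each component of a stratum in genus at least two. The constant was shown to be $1/2$ by Athreya and Chaika \cite{AC} for $\mathcal H(2)$, and by Chaika and Masur \cite{ChM} for the hyperelliptic components. Wei \cite{W2} recently obtained the value $1/2$ almost everywhere on a non-hyperelliptic component of $\mathcal H(g-1,g-1)$, using effective equidistribution.

Results for prescribed surfaces have come from genus two. Cheung \cite{Ch} treated double covers of tori with a Diophantine slit. Cheung, Hubert and Masur \cite{CHM} proved that the dimension is $0$ or $1/2$ in that family, and Wei \cite{W1} extended this to slits in other directions. The closest work is that of Wei and Yang \cite{WY}, who obtained the value $1/2$ for every non-lattice surface in the eigenform loci of nonsquare discriminant in $\mathcal H(1,1)$. These surfaces all have orbit closures of rank one. Theorem~\ref{thm:main} concerns prescribed surfaces with dense orbits in arbitrary genus.

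Trees of splittings go back to \cite{MS,Ch,CM}, and we follow the outline of \cite{WY}. The use of three consecutive twists in Proposition~\ref{prop:closing} was suggested by the bad-child estimate of \cite{WY}. Lemma~\ref{lem:adjoint} is the linear algebra of the Thurston--Veech construction \cite{Th,Ve}. The first step of Proposition~\ref{prop:sync} is a quantitative version, for tori, of an idea of Smillie and Weiss \cite{SW}. Corollary~\ref{cor:many} uses the standard non-divergence argument of Margulis and Dani.

\section{Splittings and Dehn twists}\label{sec:split}
\begin{notation}
Surfaces have area one, $m=g-1$ and $H=H_1(X;\Z)$. For $\alpha,\gamma\in H$, we write $\alpha\cdot\gamma$ for the intersection number and $\alpha\times\gamma=\xi(\alpha,\gamma)$ for the determinant of the two holonomy vectors. The form $\xi$ is $\SL_2(\R)$-invariant, and it is a Pl\"ucker vector of $P(X)$. The coordinates of holonomy are $x,y$. We put $U_s(x,y)=(x+sy,y)$ and $x_s=x+sy$.

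We fix $a_*>0$. The letters $c,C$ denote positive constants that depend only on $g$ and $a_*$ and may change from line to line. The parameter $K$ is taken large after all other parameters are chosen. For heights we use the standard estimates of \cite[Chapter 1]{BG}. In particular, a non-zero algebraic number of bounded degree and height at most $K^C$ has absolute value at least $K^{-C'}$ (Liouville's inequality).
\end{notation}

A \textit{splitting} $\cS$ presents $X$ as a cylinder $T_0$ of circumference $w$ and tori $T_j=\C/\Lambda_j$, $1\le j\le m$, each slit along an embedded segment $w$. The pieces are glued in cyclic order along their boundaries. The $m+1$ boundary loops are homologous, and we write $w$ also for their class. Let $u$ be a saddle connection crossing $T_0$, with $w\cdot u=1$. Then
\[
H=H_0\oplus H_1\oplus\dots\oplus H_m,\qquad H_0=\langle w,u\rangle,
\]
where holonomy identifies $H_j$ with $\Lambda_j$. The sum is orthogonal for the intersection form. If $a_j$ is the area of $T_j$, then $\alpha\times\gamma=a_j\,(\alpha\cdot\gamma)$ on $H_j$. We only consider splittings with all $a_j\ge a_*$.

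\begin{definition}
A \emph{bridge} is a symplectic basis $\f=(w,w';d_1,v_1;\dots;d_m,v_m)$ of $H$, with $w\cdot w'=d_j\cdot v_j=1$, such that for some sign $\sigma$ and all $j$
\begin{equation}\label{eq:bridge}
\beta_j:=w\times v_j>0,\quad \beta_j':=\sigma\,v_j\times w'>0,\quad d_j\times v_j>0,\quad \sum_j(\beta_j+\beta_j')<w\times w'.
\end{equation}
Its \emph{cost} is $\sum_j(\beta_j+\beta_j')$. It \emph{starts} at $\cS$ if $w$ is the slit of $\cS$ and
\[
H_j=\langle d_j+w,v_j\rangle,\qquad H_0=\Bigl\langle w,\,w'-\sum_jv_j\Bigr\rangle .
\]
It is \emph{$L$-bounded} if all $\beta_j,\beta_j'\ge1/L$ and the matrix of $\xi$ in the basis $\f$ has entries of size at most $L$.
\end{definition}

All costs below are smaller than a small constant $\eps_0=\eps_0(g,a_*)$. We identify $\f$ with $-\f$ and put $\Gamma_j=\langle d_j,v_j\rangle$. After reducing $d_j$ modulo $v_j$, a bridge with all $\beta_j,\beta'_j\ge C/L$ is $L$-bounded.

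\begin{lemma}\label{lem:end}
If $\f$ starts at $\cS$, then $X$ has a splitting $\cS'$, the \emph{end} of $\f$, with slit $w'$ and
\[
H_j'=\langle d_j-\sigma w',v_j\rangle,\qquad H_0'=\Bigl\langle w',\,\sigma\sum_jv_j-w\Bigr\rangle .
\]
Its areas are $a_j'=d_j\times v_j+\beta_j'$ and $a_0'=w\times w'-\sum_j\beta_j'$. For $0\le j\le m$, the area of $T_j\,\triangle\,T_j'$ is at most the cost of $\f$.
\end{lemma}

\begin{proof}
We have $0<\beta_j<a_j$. So the closed geodesics of class $v_j$ through the two ends of the slit cut $T_j$ into a parallelogram $R_j$, with sides $w$ and $v_j$, and a cylinder $D_j$ crossed by $d_j$. The union of $T_0,R_1,\dots,R_m$ is the torus $\C/\langle w,w'\rangle$ cut along a polygonal path with edges $v_1,\dots,v_m$. The cylinder $D_j$ is glued to the two sides of the edge $v_j$.

The numbers $v_j\times w'$ have a common sign, and their sum is smaller in absolute value than the area of this torus. Hence the closed geodesics of class $w'$ through the $m+1$ vertices of the path are disjoint. They cut the torus into $m$ strips, the $j$-th of which is crossed by $v_j$, and one more cylinder $T_0'$, crossed by $\sigma\sum v_j-w$. Cut along $v_j$, the $j$-th strip is a parallelogram with sides $v_j,w'$ and area $\beta'_j$. Its union with $D_j$ is a torus $T_j'$ slit along $w'$, with the stated homology. Only these parallelograms and the $R_j$ change sides.
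\end{proof}

The \textit{reverse} $\bar\f=(w',-w;\,-\sigma d_j,-\sigma v_j)$ is a bridge of sign $-\sigma$. It starts at $\cS'$, ends at $\cS$, and interchanges $\beta_j$ with $\beta'_j$. For $k=0,1,2$, the \textit{sibling} $\f^{(k)}$ is obtained by replacing $w'$ with $w'-\sigma kw$. It starts at $\cS$, and $\beta_j'$ becomes $\beta_j'+k\beta_j$.

New bridges arise as follows. Suppose that, in coordinates with $w=(1,0)$, each $\Lambda_j$ has a primitive vector $v_j$ with small positive coordinates. Choose $u_j\in H_j$ with $u_j\cdot v_j=1$, put $d_j=u_j-w$, and choose
\begin{equation}\label{eq:new}
w'\in u+\sum_jv_j+\Z w\qquad\text{with}\qquad -m-1\le x(w')<0 .
\end{equation}
This is a bridge starting at $\cS$, with $\sigma=1$ and
\[
\beta_j=y(v_j),\qquad a_*x(v_j)\le\beta_j'\le C\max(x(v_j),y(v_j)).
\]

A \textit{node} is a bridge $\f$, regarded as its starting splitting together with a pointer back to the previous one. At a node we use the coordinates in which $w=(1,0)$ and $w'$ is vertical. A \textit{step} from $\f$ is a bridge $\f^*=(w,w^*;\dots)$ starting at the same splitting. Its \textit{slope} is $x(w^*)/y(w^*)$, and it leads to the node $\overline{\f^*}$. Every step we take will have slope of absolute value at least a large constant $s_*=s_*(g,a_*)\in\Z$.

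A lattice is \textit{$(L,\delta)$-periodic} if it has a non-zero vector with $|x|\le L$ and $|y|\le\delta$. Otherwise it is \textit{$(L,\delta)$-aperiodic}.

\begin{lemma}\label{lem:per}
Let $\f$ be a node.
\begin{enumerate}
\item[(a)] The lattice $\Lambda_j$ is $(c/\beta_j,\beta_j/2)$-aperiodic.
\item[(b)] If $\Lambda_j$ is $(L,\delta)$-periodic, with $L\ge1$ and $\delta<\beta_j$, then there is $\bar z=kd_j+lv_j\in\Gamma_j$ with $0<|k|\le L$ and $|w\times\bar z|\le\delta$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $z=k(d_j+w)+lv_j\neq0$. Then $|k|a_j=|z\times v_j|\le\beta_j|x(z)|+C|y(z)|$, and $k\ne0$ if $|y(z)|<\beta_j$. Both statements follow, with $\bar z=z-kw$.
\end{proof}

\subsection{Dehn twists}
Put $z_0=w$. Choose primitive $z_j\in H_j$ for $j\ge1$, and positive integers $n_0,\dots,n_m$. The map
\[
N\gamma=\sum_{j=0}^mn_j\,(z_j\cdot\gamma)\,z_j
\]
is called a \textit{multitwist} of $\cS$. Since $N^2=0$, the symplectic map $T=1+N$ satisfies $T^n=\exp(nN)$. It fixes $w$ and preserves every $H_j$. On alternating forms it acts by $\exp(n\cN)$, where
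\[
(\cN\xi)(\alpha,\gamma)=\xi(N\alpha,\gamma)+\xi(\alpha,N\gamma),\qquad \cN^3=0 .
\]
Norms are taken in the basis $\f$. We call $N$ \textit{admissible} if its entries are at most $K^b$, where the constant $b=b(g,a_*)$ is fixed in Lemma~\ref{lem:seed}. The \textit{defect} $\df(\f)$ is the minimum of $\|\cN\xi\|$ over admissible multitwists of the starting splitting.

\begin{lemma}\label{lem:twist}
Let $\f$ be $K^4$-bounded, and let $N$ be admissible with $\Delta=\|\cN\xi\|\le K^{-C}$. Put $p=n_0/a_0\ge1$.
\begin{enumerate}
\item[(a)] Up to errors $O(K^C\Delta)$, we have $y\circ N=0$ and $x\circ N=py$. Up to sign and the same errors, $z_j=(\lambda_j,0)$ with $1\le\lambda_j\le K^C$ and $n_j\lambda_j^2/a_j=p$.
\item[(b)] Every admissible multitwist $N_1$ with $\|\cN_1\xi\|\le K^{-C}$ is proportional to $N$.
\item[(c)] If $n^2\Delta\le K^{-C}$, then $T^n\f^{(k)}$ is a step from $\f$. The matrices of $\xi$ in the bases $T^n\f^{(k)}$ and $\f^{(k)}$ differ by $O(K^Cn^2\Delta)$. Up to the same error, the slope is $np-\sigma k/(w\times w')$.
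\end{enumerate}
\end{lemma}

\begin{proof}
Take $u=w'-\sum v_j$. Since $Nw=0$ and $Nu=n_0w$,
\[
(\cN\xi)(w,\gamma)=y(N\gamma),\qquad (\cN\xi)(\gamma,u)=a_0x(N\gamma)-x(u)y(N\gamma)-n_0y(\gamma).
\]
This proves the first part of (a). For the second, apply it to a basis of $H_j$, where $N\gamma=n_j(z_j\times\gamma)z_j/a_j$, and use Lemma~\ref{lem:per}(a) for the bound $\lambda_j\geq 1$.

In (b), the two choices of $z_j$ have determinant smaller than $a_j$, so they agree up to sign. The two choices of $n_j/n_0$ are fractions of height at most $K^C$, both very close to $a_j/(a_0\lambda_j^2)$, so they agree too.

For (c), expand $\exp(n\cN)\xi$. The inequalities \eqref{eq:bridge} survive the resulting perturbation, and the slope is read from (a).
\end{proof}

\section{Splittings near quadratic planes}\label{sec:trap}
For a node $\f$ put
\[
D(\f)=\max\Bigl(\df(\f),\ \df\overline{\f^{(0)}},\ \df\overline{\f^{(1)}},\ \df\overline{\f^{(2)}}\Bigr).
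\]
In this section $\f$ is $K$-bounded and $D(\f)\le K^{-C}$. Let $N$ and $N'$ be multitwists of the start and of the end of $\f$ that realize $\df(\f)$ and $\df(\bar\f)$. Put
\[
\Delta(\xi)=\|\cN\xi\|+\|\cN'\xi\|.
\]
Orient the vectors $z_j$ of $N$ along $w$, and the vectors $z_j'$ of $N'$ along $w'$.

\begin{lemma}\label{lem:adjoint}
The matrix $(z_i\cdot z_j')_{0\le i,j\le m}$ is invertible and has positive entries. The classes $\sqrt{n_j}z_j$ and $\sqrt{n_j'}z_j'$ form a basis of $H\otimes\R$. For the inner product that makes this basis orthonormal, $N'$ is minus the adjoint of $N$.
\end{lemma}

\begin{proof}
For $j\ge1$ write $z_j=k_jw+\bar z_j$ with $\bar z_j\in\Gamma_j$. By Lemma~\ref{lem:twist}(a), the integer $k_j=z_j\cdot v_j$ is very close to $\lambda_j\beta_j/a_j$. So $k_j>0$, and the holonomy of $\bar z_j$ is very close to $\lambda_j(1-\beta_j/a_j)w$. In the same way $z_j'=k_j'w'+\bar z_j'$, where $k_j'>0$ and $\bar z'_j\in\Gamma_j$ points along $w'$. Hence
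\[
e_j:=\bar z_j\cdot\bar z_j'=\frac{\bar z_j\times\bar z_j'}{d_j\times v_j}>0 .
\]
With $k_0=k_0'=1$ and $e_0=0$ we get $z_i\cdot z_j'=k_ik_j'+\delta_{ij}e_j$. This matrix is positive, with determinant $e_1\cdots e_m$. The $z_j$ span an isotropic subspace, and so do the $z_j'$, so together they form a basis. Let $F_{ij}=\sqrt{n_in_j'}\,(z_i\cdot z_j')$. In the stated basis,
\[
N=\begin{pmatrix}0&F\\0&0\end{pmatrix},\qquad N'=\begin{pmatrix}0&0\\-F^t&0\end{pmatrix}.\qedhere
\]
\end{proof}

\begin{proposition}\label{prop:closing}
There is a quadratic plane $Q$ with $\hgt(Q)\le K^C$ and $\dist(P(X),Q)\le K^C\Delta(\xi)$, where both are measured in the basis $\f$.
\end{proposition}

\begin{proof}
The integer matrix $-(NN'+N'N)$ equals $FF^t\oplus F^tF$ in the basis of Lemma~\ref{lem:adjoint}. By the Perron--Frobenius theorem, its largest eigenvalue $\nu$ has multiplicity two. Let $Q$ be the corresponding eigenplane in cohomology. It is algebraic of bounded degree, with height at most $K^C$. The other eigenvalues are at distance at least $K^{-C}$ from $\nu$.

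By Lemma~\ref{lem:twist}(a), applied to $\f$ and $\bar\f$, the classes $x$ and $y$ are eigenvectors of this matrix with a common eigenvalue, up to errors $K^C\Delta(\xi)$. The numbers $x(z_j)$ are at least $1/2$, so the component of $x$ in $Q$ has norm at least $K^{-C}$. Therefore the approximate eigenvalue is within $K^C\Delta(\xi)$ of $\nu$, and $x,y$ are within $K^C\Delta(\xi)$ of $Q$.

It remains to show that $Q$ is quadratic. The multitwists that define $D(\f)$ give integer linear forms of size at most $K^C$ in the Pl\"ucker coordinates. They are of size at most $K^CD(\f)$ on $Q$, so they vanish on $Q$ by Liouville's inequality. For the rest of the proof, compute holonomy using the basis of $Q$ in which $w=(1,0)$ and $w'=(0,1)$. The inequalities \eqref{eq:bridge} still hold, and the identities in Lemma~\ref{lem:twist}(a) are now exact at the ends of the three siblings.

The lattice $\Gamma_j$ thus contains non-zero vectors parallel to each of $w'_k=w'-\sigma kw$, for $k=0,1,2$. These are three distinct rational directions, so $\Gamma_j\subset\kappa_j\Q^2$ for some $\kappa_j>0$. The areas at the end of $\f^{(k)}$ are
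\[
a_0(k)=1-\sum_i(\beta_i'+k\beta_i),\qquad a_j(k)=d_j\times v_j+\beta_j'+k\beta_j .
\]
Let $h_j(k)\in\kappa_j\Q$ generate the group $w_k'\times\Gamma_j$. The last identity in Lemma~\ref{lem:twist}(a) says that $a_j(k)/h_j(k)^2$ is a rational multiple of $1/a_0(k)$. So the quadratic polynomial $a_0(k)a_j(k)$ takes three values in $\kappa_j^2\Q$, and all its coefficients lie there.

Its leading coefficient is $-\beta_j\sum_i\beta_i$. Hence $\sum_i\beta_i\in\kappa_j\Q$ for every $j$, and we may take all $\kappa_j$ equal to one number $\kappa_0$. The constant coefficient then gives
\[
(1-r_1\kappa_0)(r_2\kappa_0+r_3)=r_4\kappa_0
\]
with $r_i\in\Q$ and $r_1,r_2>0$. Thus $\kappa_0$ has degree at most two, and $Q$ is defined over $\Q(\kappa_0)$.
\end{proof}

\begin{proposition}\label{prop:leave}
Let $M\ge C$ be an integer, $S=K^M$ and $\delta=K^{-10M}$. Suppose that $D(\f)<\delta$ and $\Delta(\xi)>0$. Then there is a finite tree of steps from $\f$, of depth at most $2\log_2(1/\Delta(\xi))$, with the following properties.
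\begin{enumerate}
\item Each non-terminal node has at least $S/2$ steps. Their slopes lie in $[S/2,K^CS]$, are within a factor $3$ of each other, and differ by at least $1/2$.
\item At every node, the matrix of $\xi$ is within $\delta^{1/2}$ of its matrix in $\f$ or in $\bar\f$.
\item Every terminal node $\f_1$ has $D(\f_1)\ge\delta^2$.
\end{enumerate}
\end{proposition}

\begin{proof}
Put $T=1+N$ and $T'=1+N'$. At even depth the nodes will be $W\f$, where $W$ is a word in $T$ and $T'$. From $W\f$ we take the step $WT^n\f$, and then the step $\overline{WT^nT'^{n'}\f}$. This leads to the node $WT^nT'^{n'}\f$. Here $n,n'\in[S,2S]$. The form $\eta=W^*\xi$ is replaced by
\[
\eta_{n,n'}=\exp(n'\cN')\exp(n\cN)\,\eta .
\]
We stop as soon as $\Delta(\eta)\ge\delta$.

By Lemma~\ref{lem:adjoint}, $\cN'$ is minus the adjoint of $\cN$ for the induced inner product on forms. So $\ker\cN'\cN=\ker\cN$ and $\ker\cN\cN'=\ker\cN'$. These are integer matrices of size at most $K^C$, whose non-zero singular values are therefore at least $K^{-C}$. Hence
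\[
\|\cN'\cN\eta\|+\|\cN\cN'\eta\|\ge K^{-C}\Delta(\eta).
\]
The pair $(\cN\eta_{n,n'},\cN'\eta_{n,n'})$ is a polynomial of degree at most $4$ in $(n/S,n'/S)\in[1,2]^2$. Among its coefficients are $S\cN'\cN\eta$ and $S\cN\cN'\eta$. A polynomial of bounded degree is at least $c$ times its largest coefficient at three quarters of the points of a fine grid. So for three quarters of the pairs $(n,n')$,
\[
\Delta(\eta_{n,n'})\ge cSK^{-C}\Delta(\eta)\ge2\Delta(\eta).
\]
Keep those $n$ for which at least half of the $n'$ have this property, and then keep these $n'$. This gives the bounds on the depth and on the number of steps.

Each double step changes $\eta$ by at most $K^CS^4\Delta(\eta)$. Along a path, the values $\Delta(\eta)<\delta$ at least double each time. So the total change is at most $K^CS^4\delta\le\delta^{1/2}$. This proves (2). Lemma~\ref{lem:twist}(c) shows that all the steps exist and gives the rest of (1).

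At a terminal node, $\delta\le\Delta(\eta)\le K^C\delta^{1/2}$. By Lemma~\ref{lem:twist}(b), one of its two defects is at least $K^{-b}\delta/2$. This proves (3).
\end{proof}

\section{Tree structure of splittings}\label{sec:tree}
The branches of the tree will satisfy the following form of the criterion of Masur and Smillie \cite{MS}.

\begin{theorem}\label{thm:criterion}
Let $\cS_n$ be splittings with slits $w_n$. Suppose that consecutive ones are joined by bridges with summable costs, and that $w_n\times\theta\to0$ for a unit vector $\theta$. If the direction $\theta$ is minimal, then $\theta\in\Theta_g(X)$.
\end{theorem}

\begin{proof}
By Lemma~\ref{lem:end}, the $j$-th pieces of $\cS_n$ converge in measure to a set $T_j^\infty$ of area at least $a_*$. The points whose orbit crosses the boundary of a piece of $\cS_n$ within time $t$ have area at most $gt|w_n\times\theta|$. So the $g$ disjoint sets $T_j^\infty$ are invariant. There are thus at least $g$ ergodic measures, and at most $g$ by \cite{Ka}.
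\end{proof}

\subsection{Short vectors in several lattices}
All lattices here have covolume in $[a_*,1]$, and there are at most $m$ of them. We begin with a quantitative Kronecker theorem.

\begin{lemma}\label{lem:kron}
Let $\mu,\vartheta\in\R^p$ and $\zeta>0$, and let $\rho>0$ be small. Suppose that each $k\in\Z^p$ with $\|k\|_\infty\le\rho^{-3}$ satisfies $|k\cdot\mu|\ge\zeta$ or $|k\cdot\vartheta|\le1/10$. Then $t\mu$ is within $\rho$ of $\vartheta+\Z^p$ for some $t$ with $|t|\le2\rho^{-p}/\zeta$.
\end{lemma}

\begin{proof}
Let $\Phi(x)=\prod_i\cos^{2n}(\pi x_i)$ with $n=\lfloor\rho^{-3}\rfloor$. Its Fourier coefficients are non-negative with sum $1$, and $\widehat\Phi(0)\ge\rho^{2p}$. Let $V=2\rho^{-p}/\zeta$. The average of $\Phi(t\mu-\vartheta)$ against the triangular density on $[-V,V]$ is
\[
\sum_k\widehat\Phi(k)\cos(2\pi k\cdot\vartheta)\Bigl(\frac{\sin\pi Vk\cdot\mu}{\pi Vk\cdot\mu}\Bigr)^2\ge\widehat\Phi(0)-(V\zeta)^{-2}\ge\rho^{2p}/2 .
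\]
But $\Phi\le e^{-c/\rho}$ at distance more than $\rho$ from $\Z^p$.
\end{proof}

A lattice is \textit{$R$-long on an interval $I$} if $\sup_{s\in I}|x_s(v)|\ge R$ for each of its non-zero vectors $v$.

\begin{proposition}\label{prop:sync}
Let $R\ge C$ and $|I|\ge R$, and let $\Lambda_1,\dots,\Lambda_p$ be $R$-long on the compact interval $I$. Then there is $s\in I$ such that every $U_s\Lambda_j$ has a primitive vector in the square $[\,|I|^{-1},R^{-c}\,]^2$.
\end{proposition}

\begin{proof}
We use induction on $p$. Let $a_j$ be the covolume of $\Lambda_j$. We will choose a large constant $B$, and then a much larger constant $E_p$. Put $E_f=3E_{f+1}^2$ for $0\le f<p$. Let $r=R^\gamma$, where $\gamma>0$ is small in terms of these constants, and put $r_f=7^{-f}r$.

\medskip\noindent
\textbf{Claim 1.} \textit{There are $L\in[r,R^{1/10}]$, an interval $J$ in the middle third of $I$ with $|J|\ge L^{E_p}$, and primitive $z_j\in\Lambda_j$, such that $r_p\le|x_s(z_j)|\le L$ on $J$ for all $j$.}

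We choose the $z_j$ one at a time. After $f$ choices we will have $|J|\ge L^{E_f}$, the chosen vectors will satisfy $r_f\le|x_s|\le L$ on $J$, and the remaining lattices will be $r_f$-long on $J$. At the start, $L=r$ and $J$ is the middle third of $I$.

Put $L'=L^{E_{f+1}}$. By Minkowski's theorem, a remaining lattice has a primitive vector $z$ with $|y(z)|\le1/L'$ and $|x_s(z)|\le L'$ at the midpoint of $J$. There are two cases.

If $|x_s(z)|\le L'^2$ throughout $J$, put $J'=J$ and replace $L$ by $L'^2$.

Otherwise $x_s(z)$ vanishes near the midpoint of $J$, and $|x_s(z)|\le r_f$ on a subinterval of $J$ of length at least $4L'$. Let $J'$ be a longest closed subinterval of $J$ on which some primitive vector of some remaining lattice satisfies $|x_s|\le r_f$. Rename that vector $z$. By maximality, all remaining lattices are $r_f$-long on $J'$.

In both cases $r_f\le\sup_{J'}|x_s(z)|\le L$. Choose $z$, and replace $J$ by the quarter of $J'$ at the end where $|x_s(z)|$ is largest. There $|x_s(z)|\ge r_f/2$. The supremum of the absolute value of an affine function drops by a factor at most $7$ on this quarter. So the conditions hold for $f+1$. The final $L$ is a bounded power of $r$, which proves Claim 1.

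\medskip
Let $\eta=\max_j|y(z_j)|$, say attained at $j=1$. Since $\Lambda_1$ is $R$-long on $I$,
\[
R/(2|I|)\le\eta\le2L^{1-E_p}.
\]
All the times used below are within $3L/\eta$ of $J$, so they lie in $I$. Fix $s_0\in J$, write $s=s_0+\tau/\eta$, and put
\[
x_j(\tau)=x_s(z_j)=\omega_j+\hat y_j(\tau-\tau_0).
\]
Here $\hat y_j=y(z_j)/\eta$, and $\tau_0\in[-L,L]$ is defined by $\omega_1=0$. By pigeonholing, there is $L_1\in[L,L^{B^p}]$ such that each $|\omega_j|$ is at most $L_1^{-B}$ or at least $L_1^{-1}$. Let $\alpha$ be the set of indices of the first kind. Then $1\in\alpha$, and $|\hat y_j|\ge1/(2L)$ for $j\in\alpha$.

If $\alpha$ contains every index, take $\tau=\tau_0+1/L$ and the vectors $\pm z_j$ with positive second coordinate. They lie in the required square. This settles the case $p=1$ in particular.

Suppose now that $\alpha$ is a proper subset. Put $\mu_j(\tau)=a_j/x_j(\tau)^2$, and let a subscript $\alpha$ denote restriction to the indices in $\alpha$.

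\medskip\noindent
\textbf{Claim 2.} \textit{There is $\tau\in[0,1]$ such that every $k\in\Z^p$ with $\|k\|_\infty\le L^{18}$ satisfies
\[
|k_\alpha\cdot\mu_\alpha(\tau)|\le L_1^{C}\bigl(|k\cdot\mu(\tau)|+L_1^{-B}\bigr),
\]
where $C$ does not depend on $B$.}

Replacing $\omega_j$ by $0$ for $j\in\alpha$ changes $\mu_j$ by $O(L_1^{-B})$ on $[0,1]$. After this change, $k_\alpha\cdot\mu_\alpha=c_k/(\tau-\tau_0)^2$ for a constant $c_k$. The function
\[
(k\cdot\mu(\tau))\,(\tau-\tau_0)^2\prod_{j\notin\alpha}x_j(\tau)^2
\]
is a polynomial of degree at most $2p$. Its value at $\tau_0$ is $c_k\prod_{j\notin\alpha}\omega_j^2$. So its supremum on $[0,1]$ is at least $L_1^{-C}|c_k|$. By the Remez inequality, it is at least $L_1^{-C'}|c_k|$ outside a subset of $[0,1]$ of measure $L^{-19p}$. A union bound over $k$ proves Claim 2.

\medskip
Fix this $\tau$, and let $s_1$ be the corresponding time. Change signs so that $\lambda_j=x_j(\tau)>0$. The lattice $U_{s_1}\Lambda_j$ has a basis within $O(\eta)$ of
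\[
(\lambda_j,0),\qquad(t_j,a_j/\lambda_j),\qquad\text{where }|t_j|\le\lambda_j .
\]
Let $\Lambda_j^0$ be the lattice spanned by these two vectors. It is invariant under $U_{1/\mu_j}$, and it is $r_p/2$-long on $[0,L^3]$.

Apply the induction hypothesis separately to $(\Lambda^0_j)_{j\in\alpha}$ and $(\Lambda^0_j)_{j\notin\alpha}$. We get times $s',s''\in[0,L^3]$ at which the lattices of the respective family have primitive vectors in $[L^{-3},r^{-c}]^2$. Put $\vartheta_j=s'\mu_j$ for $j\in\alpha$, and $\vartheta_j=s''\mu_j$ otherwise. Then
\[
k\cdot\vartheta=s''\,k\cdot\mu+(s'-s'')\,k_\alpha\cdot\mu_\alpha .
\]
If $B$ is large, Claim 2 verifies the hypothesis of Lemma~\ref{lem:kron} with $\rho=L^{-6}$ and $\zeta=L_1^{-B}$. So there is $t$, with $|t|\le L_1^{2B}$, such that each $U_t\Lambda_j^0$ is a shear by $O(L^{-4})$ of $U_{s'}\Lambda_j^0$ or $U_{s''}\Lambda_j^0$, as appropriate.

The chosen vectors have coefficients at most $L_1^{3B}$ in the bases above. The corresponding vectors of $U_{s_1+t}\Lambda_j$ therefore differ from them by $O(L^{-4}+\eta L_1^{6B})$. If $E_p$ is large, these vectors lie in $[L^{-3}/2,2r^{-c}]^2$.
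\end{proof}

\begin{corollary}\label{cor:many}
There is a constant $c_1\in(0,1)$ with the following property. Let $R\ge C$ and $\delta\le1$, let $\Lambda_1,\dots,\Lambda_p$ be $(3R^2,\delta)$-aperiodic, and let $S\ge R^6/\delta$. Then there are at least $S/(8R^5)$ times $s\in[S,2S]$, pairwise at least $R^5$ apart, at which every $U_s\Lambda_j$ has a primitive vector in $[R^{-5},R^{-c_1}]^2$.
\end{corollary}

\begin{proof}
A vector with $|x_s|<R^2$ on $[S,2S]$ has $|x|\le3R^2$ and $|y|\le\delta$. So the lattices are $R^2$-long on $[S,2S]$.

Cut $[S,2S]$ into intervals of length $R^5$, discarding a remainder. If $\Lambda_j$ is not $R$-long on one of them, then it has a primitive vector $v$ with $|y(v)|\le2R^{-4}$ and $|x_s(v)|<R$ there. For distinct pairs $\pm v$ with $|y(v)|\le2R^{-4}$, the sets $\{s\in[S,2S]:|x_s(v)|\le R^2\}$ are disjoint, because determinants in $\Lambda_j$ are at least $a_*$. In each such set $|x_s(v)|$ reaches $R^2$, so $|x_s(v)|<R$ on a proportion at most $C/R$ of it.

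Hence all the lattices are $R$-long on at least half of the intervals. Apply Proposition~\ref{prop:sync} to every second such interval.
\end{proof}

\subsection{Inductive step}
Call a step from a node of cost $\eps$ \textit{$A$-controlled} if it is $K^A$-bounded, its cost is at most $\eps^c$, and its slope satisfies $s_*\le|s|\le K^A$. The next lemma passes from one aperiodic torus to $m$ of them.

\begin{lemma}\label{lem:spread}
There is a constant $B$ such that for every $A_0$ there is $A$ with the following property. Let $\f$ be a $K^4$-bounded node, and suppose that one of its tori is $(K^B,K^{-A_0})$-aperiodic. Then at most one $A$-controlled step leads to a node all of whose tori are $(K,K^{-A})$-aperiodic.
\end{lemma}

\begin{proof}
Let $\eps$ be the cost of $\f$. Let $E$ be a large constant, put $B=E^{m+1}$, and assume $A_0\ge3B$, as we may. Each torus has, up to sign, at most one primitive vector with $|x|\le K^B$ and $|y|\le K^{-A_0}$. Pigeonhole first the heights and then the lengths of these vectors. We obtain $\eta\in[K^{-A_0E^m},K^{-A_0}]$ and $L\in[K,K^{E^m}]$ such that each $\Lambda_j$ satisfies one of the following:
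\begin{enumerate}
\item[(i)] it is $(L^E,\eta)$-aperiodic;
\item[(ii)] it has a primitive vector $z_j$ with $0<\lambda_j:=x(z_j)\le L$ and $|y(z_j)|\le\eta^E$.
\end{enumerate}
Let $J$ be the set of indices of type (i). It is non-empty by hypothesis. If it contains all indices, no step is needed. For $j\notin J$ put $h_j=a_j/\lambda_j$, and note that $\lambda_j\ge c/\eps$ by Lemma~\ref{lem:per}(a). Quantities of size at most $\eta^{E/2}$ will be called negligible.

\medskip\noindent
\textbf{Claim 1.} \textit{There is $R$ with $L^{20/c_1}\le R\le L^{E/3}$ such that no integer combination of the numbers $a_0,\ h_j,\ a_0\lambda_i,\ h_j\lambda_i$ $(i,j\notin J)$, with coefficients at most $L^{14}$, has absolute value in $[R^{-6},R^{-c_1/2}]$.}

Let $q$ be the number of these quantities. Try $q+1$ values of $R$, each a large fixed power of the previous one. If all of them fail, the $q+1$ coefficient vectors satisfy a non-trivial integer relation with coefficients at most $L^C$, by Cramer's rule. But the first combination that occurs in this relation is far larger than the sum of the others. So one value works, and it is at most $L^{E/3}$ if $E$ is large.

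\medskip\noindent
\textbf{Construction of the step.}
Apply Corollary~\ref{cor:many} to the lattices with $j\in J$, taking $S=\eta^{-2}$. This gives a time $s_1$ and vectors $v_j$, $j\in J$. On the interval $I=[s_1,s_1+L^3]$ these vectors stay in $[R^{-5},2R^{-c_1/2}]^2$, and their heights are at most $R^{-c_1}$.

For $j\notin J$, the lattice $\Lambda_j$ is $c/\eps$-long on $I$. Indeed, $U_sz_j$ differs negligibly from $(\lambda_j,0)$. A vector with $|x_s|\le L$ on $I$ has $|y|\le2L^{-2}$, so its determinant with $z_j$ is less than $a_*$, and it is a multiple of $z_j$. Proposition~\ref{prop:sync} now gives $s\in I$ and primitive vectors $v_j\in[L^{-3},\eps^c]^2$ of $U_s\Lambda_j$, for $j\notin J$.

We work in the sheared coordinates from now on. Formula \eqref{eq:new} gives $m+1$ steps, with second vectors $w^*_n=w^*_0-nw$ for $0\le n\le m$. They are $A$-controlled if $A$ is large. For $j\in J$ they have $\beta_j'\le CR^{-c_1/2}\le K^{-2}$. By Lemma~\ref{lem:per}(a), the new $j$-th torus is then $(K,K^{-A})$-aperiodic. The next claim completes the proof.

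\medskip\noindent
\textbf{Claim 2.} \textit{For each $i\notin J$, at most one $n$ makes the new $i$-th torus $(K,K^{-A})$-periodic.}

For $j\notin J$ put $k_j=z_j\cdot v_j$. Then $1\le k_j\le L$, and $y(v_j)=k_jh_j$ up to a negligible error. So, up to a negligible error, the common height of the $w^*_n$ is
\[
y^*=a_0+\sum_{j\notin J}k_jh_j+y_J,\qquad y_J=\sum_{j\in J}y(v_j)\in[R^{-5},mR^{-c_1}].
\]
The class $\bar z_i=z_i-k_iw$ lies in $\Gamma_i$. Its holonomy differs negligibly from $(\bar\lambda_i,0)$, where $\bar\lambda_i=\lambda_i-k_i\in[1/2,L]$. Put
\[
r(n)=\frac{w_n^*\times v_i}{w_n^*\times\bar z_i}.
\]
Up to a negligible error, $r(n)$ is an arithmetic progression with difference $\pm k_ih_i/(y^*\bar\lambda_i)$.

Suppose that $n$ makes the new torus periodic. Lemma~\ref{lem:per}(b), applied to the new node, gives $\bar z\in\Gamma_i$ with $|w_n^*\times\bar z|\le K^{-A}$. We can write $k_i\bar z=k\bar z_i+lv_i$ with $0<|k|\le K$. Since $|w_n^*\times v_i|\ge cL^{-3}$, we have $0<|l|\le L^6$, and $r(n)$ is within $CLK^{-A}$ of $-k/l$.

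If this happens for two values of $n$, subtraction gives integers $p_1,p_2$ with $|p_1|\le2L^7$ and $0<|p_2|\le mL^{13}$ such that
\[
\Bigl|\,p_1\Bigl(a_0+\sum_{j\notin J}k_jh_j\Bigr)(\lambda_i-k_i)-p_2h_i\;+\;p_1y_J\bar\lambda_i\,\Bigr|\le L^C(K^{-A}+\eta^{E/2})<R^{-6},
\]
for $A$ large. Here $p_1\ne0$, because $h_i\ge a_*/L$. So the last term on the left has absolute value in $[R^{-5}/2,R^{-c_1/2}/2]$. The other terms form a combination covered by Claim 1. The left side is therefore at least $R^{-5}/4$, a contradiction.
\end{proof}

\begin{lemma}\label{lem:seed}
The constant $b$ can be chosen so that for every large $A_1$ there is $A$ with the following property. If $\f$ is a $K^3$-bounded node with $\df(\f)\ge K^{-A_1}$, then at most two $A$-controlled steps lead to a node all of whose tori are $(K,K^{-A})$-aperiodic.
\end{lemma}

\begin{proof}
Put $\delta_1=K^{-A_1}$. If some torus is $(K^B,\delta_1^3)$-aperiodic, apply Lemma~\ref{lem:spread}. Otherwise each $\Lambda_j$ has a primitive vector $z_j$ with $0<\lambda_j=x(z_j)\le K^B$ and $|y(z_j)|\le\delta_1^3$. Put $\lambda_0=1$. Dirichlet's theorem gives positive integers $n_j\le K^C$ such that the numbers $p_j=n_j\lambda_j^2/a_j$ satisfy
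\[
\tau:=\max_j|p_j-p_0|\le K^{-2B-20}.
\]
The resulting multitwist $N$ has entries bounded by a power of $K$ that does not depend on $A_1$. We let $b$ be this exponent.

For bounded $n$, the map $T^n$ acts on the holonomy of $H_j$ as $U_{np_j}$, up to an error $K^C\delta_1^3$. In particular $\|\cN\xi\|\le K^C(\tau+\delta_1^3)$. Since $\df(\f)\ge\delta_1$, this gives $\tau\ge\delta_1^2$.

Take $n=2s_*$ and $n=2s_*+1$. After undoing the shear $U_{np_0}$, the basis $T^n\f$ has holonomy within $O(K^4\tau)$ of that of $\f$. So $T^n\f$ is a $K^4$-bounded step of slope $np_0+O(1)$, with almost the same cost as $\f$. Since $w'=u+\sum v_j$, the map $T^n$ acts on the holonomy of $w'$ as $U_{n\bar p}$, up to an error $K^C\delta_1^3$, where
\[
\bar p=\frac{a_0p_0+\sum_j\beta_jp_j}{a_0+\sum_j\beta_j},\qquad|\bar p-p_0|\le\tau/2 .
\]
Choose $j$ with $|p_j-p_0|=\tau$. Then $\tau/2\le|\bar p-p_j|\le2\tau$. Up to an error $K^C\delta_1^3$,
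\[
\rho(n):=\frac{T^nw'\times T^nd_j}{T^nw'\times T^nv_j}=\phi\bigl(n(\bar p-p_j)\bigr),\qquad\phi(t)=\frac{U_tw'\times d_j}{U_tw'\times v_j}.
\]
In the relevant range,
\[
|\phi'(t)|=\frac{(w\times w')^2\,(d_j\times v_j)}{(U_tw'\times v_j)^2}\in[c,K^7].
\]
So the two values of $\rho(n)$ differ by at least $c\delta_1^2$ and at most $K^{-2B}/2$. They cannot both be within $K^4\delta_1^3$ of fractions with denominator at most $K^B$. By Lemma~\ref{lem:per}(b), one of the two steps leads to a node whose $j$-th torus is $(K^B,\delta_1^3)$-aperiodic. Now apply Lemma~\ref{lem:spread}.
\end{proof}

\begin{theorem}[Inductive step]\label{thm:step}
Suppose that $P(X)$ is not quadratic. For every large integer $M$ there is $A$ with the following property. Let $\f$ be a $K$-bounded node of cost $\eps\le\eps_0$. Then there is a finite tree of steps from $\f$, called a \emph{phase}, in which every path has three parts.
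\begin{enumerate}
\item If $D(\f)<K^{-10M}$, there are at most $2\log_2(1/\Delta(\xi))$ steps as in Proposition~\ref{prop:leave}. Otherwise this part is empty.
\item There are at most three steps without branching, with $s_*\le|s|\le K^A$.
\item There is one step chosen among at least $K^{MA-1}$. Their slopes satisfy $K^{MA}/2\le|s|\le3K^{MA}$, are within a factor $3$ of each other, and differ by at least $1/2$.
\end{enumerate}
All the bridges are $K^A$-bounded with cost at most $\eps^c$, and all the areas $a_j$ stay within $C\eps^c$ of their initial values. The terminal nodes are $K$-bounded with cost at most $K^{-c}$.
\end{theorem}

\begin{proof}
Put $\delta=K^{-10M}$. If $D(\f)<\delta$, then $\Delta(\xi)>0$ by Proposition~\ref{prop:closing}, and we apply Proposition~\ref{prop:leave}. By part (2) of that proposition, costs stay below $2\eps$ and areas stay within $2\eps$ of their initial values. In either case we arrive at $K^2$-bounded nodes $\f_1$ with $D(\f_1)\ge\delta^2$.

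If $\df(\f_1)\ge\delta^4$, apply Lemma~\ref{lem:seed}. Otherwise let $N$ realize $\df(\f_1)$, and choose $k$ with $\df\overline{\f_1^{(k)}}\ge\delta^2$. By Lemma~\ref{lem:twist}(c), the step $T^{2s_*}\f_1^{(k)}$ leads to a $K^3$-bounded node of defect at least $\delta^2/2$. Apply Lemma~\ref{lem:seed} to that node.

All tori are now $(K,K^{-A})$-aperiodic. Apply Corollary~\ref{cor:many} with $R=K^{1/10}$ and $S=K^{MA}$. At each of the resulting times $s$, formula \eqref{eq:new} gives a $K$-bounded step of cost at most $K^{-c}$ and slope $-s+O(1)$. Finally $K^{-c}\le\eps^c$, since $\eps\ge1/K$.
\end{proof}

\subsection{The tree $\mathcal T(M)$}
Let $X$ be Diophantine. Suppose we are given a \textit{root}, that is, a node of sufficiently small cost whose splitting has all $a_j\ge2a_*$. Apply an element of $\SL_2(\R)$ to $X$ so that the two slits of the root have equal length. This does not affect the dimensions we study. Lengths and angles are now measured on this fixed surface.

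Along a path, let $w_n$ be the slit at the $n$-th node and $s_n$ the slope of the next step. Let $w_{-1}$ be the other slit of the root. We have $a_*\le|w_n\times w_{n+1}|\le1$, and
\[
w_{n+1}=(w_n\times w_{n+1})\Bigl(s_nw_n+\frac{w_{n-1}}{w_n\times w_{n-1}}\Bigr).
\]
Since $|s_n|\ge s_*$ is large, induction gives
\begin{equation}\label{eq:length}
c|s_n|\,|w_n|\le|w_{n+1}|\le C|s_n|\,|w_n|,\qquad|w_{n+1}|\ge3|w_n|,
\end{equation}
with $c,C$ independent of $s_*$.

The \textit{time} of the $n$-th node is $t=t_*+\log(|w_n|/|w_0|)$, where $t_*$ is large in terms of $X$, $M$ and the root. Starting from the root, attach a phase with $K=e^{\sqrt t}$, and repeat this at each terminal node with its own time $t$. Since $K$ increases along a path, each terminal node satisfies the boundedness hypothesis of the next phase. The result is the tree $\mathcal T(M)$.

\begin{lemma}\label{lem:sum}
All splittings in $\mathcal T(M)$ have $a_j\ge a_*$, so the construction never stops. The costs are summable along every infinite path.
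\end{lemma}

\begin{proof}
A phase that follows one begun at time $t$ starts with cost at most $e^{-c\sqrt t}$. The starting times of successive phases differ by at least $1$. By Theorem~\ref{thm:step}, the total change of any $a_j$ is at most
\[
C\eps^c+C\sum_{i\ge0}e^{-c\sqrt{t_*+i}}<a_*,
\]
where $\eps$ is the cost of the root.

Consider a phase begun at time $t$. A node and a step from it start at the same splitting, and both bases have holonomy at most $K^{CMA}$ in the coordinates of the node. Coefficients within each $H_j$ are determinants divided by $a_j$. So the two bases differ by a symplectic integer matrix of size at most $K^{CMA}$. At most $t$ steps precede the phase. Hence its first node differs from the basis fixed in Definition~\ref{def:dio} by a matrix of size at most $e^{t^2}$.

If part (1) of the phase occurs, Proposition~\ref{prop:closing} therefore gives a quadratic plane $Q$ with
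\[
\hgt(Q)\le e^{Ct^2},\qquad\dist(P(X),Q)\le e^{Ct^2}\Delta(\xi).
\]
The Diophantine condition now bounds $\log(1/\Delta(\xi))$, and shows that each path through the phase has at most $t^{\lambda}$ steps, where $\lambda=2\kappa+1$. The next phase begins at a time at most $t^{\lambda+1}$. So the costs along a path through that next phase add up to at most $t^{\lambda(\lambda+1)}e^{-c\sqrt t}$. These bounds are summable.
\end{proof}

\section{Initial step}\label{sec:initial}
\begin{lemma}\label{lem:root}
\begin{enumerate}
\item[(a)] A surface with a splitting lies in $\Hodd$.
\item[(b)] If $X$ has a splitting in which no $\Lambda_j$ contains a non-zero vector parallel to $w$, then $X$ has roots of arbitrarily small cost, for a suitable $a_*$.
\item[(c)] If $X\in\Hodd$ has a dense orbit, then $X$ has roots of arbitrarily small cost, with $a_*=1/(4g)$.
\end{enumerate}
\end{lemma}

\begin{proof}
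(a) The gluing identifies all the ends of the slits, so there is a single zero. A hyperelliptic involution would act by $-1$ on $H$. It would preserve the family of boundary loops and the piece $T_0$, and it would exchange the two sides of $T_0$. So it would exchange $T_1$ and $T_m$. Since $m\ge2$, this contradicts the fact that it preserves $H_1$.

For the spin parity we use the formula $\sum(\operatorname{ind}\alpha_i+1)(\operatorname{ind}\gamma_i+1)$ over a symplectic basis of curves \cite{KZ}. Each torus has a basis of curves of index $0$ avoiding the slit, and contributes $1$. The remaining pair consists of the core of $T_0$, of index $0$, and a curve that crosses $T_0$ and turns once around an end of each slit, of index $\pm m$. The total is $m+(m+1)$, which is odd.

(b) For every $R$, the lattices are $(3R^2,\delta)$-aperiodic for some $\delta>0$. Corollary~\ref{cor:many} and formula \eqref{eq:new} give a bridge of cost at most $CR^{-c_1}$.

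(c) The data $w,u,\Lambda_1,\dots,\Lambda_m$ are period coordinates, and \eqref{eq:bridge} is an open condition. So the surfaces having a bridge of cost less than $\eps$, starting at a splitting with all $a_j>1/(2g)$, form an open $\SL_2(\R)$-invariant set. It is non-empty by (a) and (b), so it meets every dense orbit.
\end{proof}

For an explicit example, take $w=(1,0)$, $u=(0,1)$ and $\Lambda_j=\Z(1,j\sqrt[3]2)+\Z(0,1)$, and rescale to area one. The plane of this surface has a cubic field of definition, so the surface is Diophantine by Liouville's inequality. Part (b) applies, and so does Theorem~\ref{thm:lower} below.

\section{Cantor set and Hausdorff dimension $1/2$}
By \eqref{eq:length}, the directions of the $w_n$ converge along each infinite path in $\mathcal T(M)$. The limit $\theta$, viewed as a unit vector, satisfies
\begin{equation}\label{eq:limit}
\angle(w_n,\theta)\le\frac{C}{|w_n||w_{n+1}|}\le\frac{C}{s_*|w_n|^2}.
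\end{equation}
Let $E(M)$ be the set of these limits.

\begin{lemma}\label{lem:sep}
If two paths agree up to $w_{n-1}$ and differ at $w_n$, then the angle between their limits is at least $c/|w_n|^2$.
\end{lemma}

\begin{proof}
Let $w_n$ and $w_n^*$ be the two slits. The slopes of the two steps differ by at least $1/2$, so $|w_n\times w_n^*|\ge a_*^2/2$. The slopes are within a factor $3$ of each other, so $|w_n|$ and $|w_n^*|$ are comparable by \eqref{eq:length}. Hence $\angle(w_n,w_n^*)\ge c/|w_n|^2$. Since $s_*$ is large, \eqref{eq:limit} finishes the proof.
\end{proof}

\begin{theorem}\label{thm:lower}
Let $X$ be Diophantine. Suppose that, for some $a_*>0$, it has roots of arbitrarily small cost. Then $\dim_H\Theta_g(X)\ge1/2$.
\end{theorem}

\begin{proof}
By \eqref{eq:limit}, $w_n\times\theta\to0$ along every path. Lemma~\ref{lem:sum} and Theorem~\ref{thm:criterion} show that every minimal direction in $E(M)$ lies in $\Theta_g(X)$. Only countably many directions are not minimal. So it is enough to bound $\dim_HE(M)$ from below.

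Let $\mu$ be the probability measure on $E(M)$ obtained by choosing each step uniformly at random. Along a path, let $b_i$ be the number of steps available at the $i$-th node. We compare $b_i$ with the growth of $|w_i|$ within a phase, using \eqref{eq:length}.

A step in part (1) has $b_i\ge K^M/2$, and it multiplies the length by at most $K^{M+C}$. Parts (2) and (3) together have at least $K^{MA-1}$ choices, and they multiply the length by at most $K^{MA+4A}$. An unfinished part (2) multiplies the length by at most $K^{4A}$. Since $\log K=O(\sqrt{\log|w_n|})$, we obtain
\[
\sum_{i<n}\log b_i\ge\Bigl(1-\frac CM-o(1)\Bigr)\log|w_n|,\qquad\log|w_{n+1}|=(1+o(1))\log|w_n|,
\]
uniformly over paths as $n\to\infty$. Here $C$ does not depend on $M$.

Let $\theta\in E(M)$ and let $r>0$ be small. Along the path to $\theta$, take the largest $n$ with $r<c/|w_n|^2$, where $c$ is the constant of Lemma~\ref{lem:sep}. Every path whose limit is within $r$ of $\theta$ agrees with this path up to $w_n$. Since $r\ge c/|w_{n+1}|^2$,
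\[
\mu(B(\theta,r))\le\prod_{i<n}b_i^{-1}\le r^{\frac12(1-C/M)-o(1)} .
\]
The mass distribution principle gives $\dim_HE(M)\ge\frac12(1-C/M)$. Now let $M\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Lemma~\ref{lem:root}(c) and Theorem~\ref{thm:lower} give $\dim_H\Theta_g(X)\ge1/2$. On the other hand, $\Theta_g(X)\subset\NUE(X)$, and $\dim_H\NUE(X)\le1/2$ by \cite{Ma}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
Orbit closures are affine invariant submanifolds \cite{EMM}. By \cite[Theorem 1.5]{EFW}, all but finitely many of those in a given stratum have rank one and a field of definition of degree at most two. On such a submanifold $P(X)$ is quadratic. Let $Z$ be the union of the remaining proper ones. Then every Diophantine surface outside $Z$ has a dense orbit, and Theorem~\ref{thm:main} applies to it.

The number of quadratic planes of height at most $h$ is $O(h^C)$. If $X$ is not Diophantine, then either $P(X)$ is quadratic, or for every $n$ it lies within $\hgt(Q)^{-n}$ of infinitely many quadratic planes $Q$. Such planes form a set of Hausdorff dimension zero. In period coordinates on the area-one locus, the map $X\mapsto P(X)$ is a submersion with three-dimensional fibres. This proves (1).

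If $P(X)$ is algebraic and not quadratic, Liouville's inequality gives $\dist(P(X),Q)\ge c_X\hgt(Q)^{-C_X}$ for all quadratic $Q$. So $X$ is Diophantine, which proves (2).
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:residual}]
Work in a period chart. Let $F_n(X)$ be the set of minimal directions having two invariant probability measures whose asymptotic cycles are at least $1/n$ apart. In a minimal direction, distinct invariant measures have distinct asymptotic cycles \cite{Ka}. So $\NUE(X)$ is the increasing union of the $F_n(X)$, up to a countable set.

Let $Y$ be square-tiled and let $\theta$ be irrational. The flow on $Y$ in the direction $\theta$ is uniquely ergodic and has no saddle connection \cite{Ve}. So the first return loops to a short transversal have nearly equal homology classes, after division by their return times. These loops persist for $(X,\theta')$ near $(Y,\theta)$, and all asymptotic cycles lie in the convex hull of their normalized classes. Hence $\theta'\notin F_n(X)$ for such pairs.

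Cover the rational directions by open arcs $I_i$ with $\sum|I_i|^{1/n}<1/n$. The complement of the arcs is compact, so $F_n(X)\subset\bigcup I_i$ for all $X$ near $Y$. Square-tiled surfaces are dense. So for each $n$, the set $F_n(X)$ has such a cover for all $X$ in a dense open set. On the intersection of these open sets, every $F_n(X)$ has dimension zero. Surfaces with dense orbits are residual as well, since the action is topologically transitive.
\end{proof}

\begin{thebibliography}{EMM15}
\bibitem[AC15]{AC} J.~Athreya and J.~Chaika, \emph{The Hausdorff dimension of non-uniquely ergodic directions in $H(2)$ is almost everywhere $1/2$}, Geom. Topol. 19 (2015), 3537--3563.
\bibitem[BG06]{BG} E.~Bombieri and W.~Gubler, \emph{Heights in Diophantine geometry}, Cambridge University Press, 2006.
\bibitem[ChM20]{ChM} J.~Chaika and H.~Masur, \emph{The set of non-uniquely ergodic $d$-IETs has Hausdorff codimension $1/2$}, Invent. Math. 222 (2020), 749--832.
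\bibitem[Che03]{Ch} Y.~Cheung, \emph{Hausdorff dimension of the set of nonergodic directions}, Ann. of Math. 158 (2003), 661--678.
\bibitem[CHM11]{CHM} Y.~Cheung, P.~Hubert and H.~Masur, \emph{Dichotomy for the Hausdorff dimension of the set of nonergodic directions}, Invent. Math. 183 (2011), 337--383.
\bibitem[CM06]{CM} Y.~Cheung and H.~Masur, \emph{Minimal non-ergodic directions on genus-2 translation surfaces}, Ergodic Theory Dynam. Systems 26 (2006), 341--351.
\bibitem[EFW18]{EFW} A.~Eskin, S.~Filip and A.~Wright, \emph{The algebraic hull of the Kontsevich--Zorich cocycle}, Ann. of Math. 188 (2018), 281--313.
\bibitem[EMM15]{EMM} A.~Eskin, M.~Mirzakhani and A.~Mohammadi, \emph{Isolation, equidistribution, and orbit closures for the $\SL(2,\R)$ action on moduli space}, Ann. of Math. 182 (2015), 673--721.
\bibitem[Kat73]{Ka} A.~Katok, \emph{Invariant measures of flows on oriented surfaces}, Soviet Math. Dokl. 14 (1973), 1104--1108.
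\bibitem[KMS86]{KMS} S.~Kerckhoff, H.~Masur and J.~Smillie, \emph{Ergodicity of billiard flows and quadratic differentials}, Ann. of Math. 124 (1986), 293--311.
\bibitem[KZ03]{KZ} M.~Kontsevich and A.~Zorich, \emph{Connected components of the moduli spaces of Abelian differentials with prescribed singularities}, Invent. Math. 153 (2003), 631--678.
\bibitem[Mas92]{Ma} H.~Masur, \emph{Hausdorff dimension of the set of nonergodic foliations of a quadratic differential}, Duke Math. J. 66 (1992), 387--442.
\bibitem[MS91]{MS} H.~Masur and J.~Smillie, \emph{Hausdorff dimension of sets of nonergodic measured foliations}, Ann. of Math. 134 (1991), 455--543.
\bibitem[SW04]{SW} J.~Smillie and B.~Weiss, \emph{Minimal sets for flows on moduli space}, Israel J. Math. 142 (2004), 249--260.
\bibitem[Thu88]{Th} W.~Thurston, \emph{On the geometry and dynamics of diffeomorphisms of surfaces}, Bull. Amer. Math. Soc. 19 (1988), 417--431.
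\bibitem[Vee89]{Ve} W.~Veech, \emph{Teichm\"uller curves in moduli space, Eisenstein series and an application to triangular billiards}, Invent. Math. 97 (1989), 553--583.
\bibitem[Wei25]{W1} Y.~Wei, \emph{Dichotomy for the Hausdorff dimension of nonergodic directions on translation surfaces}, arXiv:2507.15870.
\bibitem[Wei26]{W2} Y.~Wei, \emph{Hausdorff dimension of nonergodic directions in higher genus via effective equidistribution}, arXiv:2611.07833.
\bibitem[WY26]{WY} Y.~Wei and P.~Yang, \emph{Hausdorff dimension of non-uniquely ergodic directions in eigenform loci}, arXiv:2607.24181.
\end{thebibliography}
\end{document}
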